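\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\ST}{\mathrm{ST}}
\newcommand{\tqed}{\hfill$\Box$}

\title{Functional limit theorems\\ for one-parameter families of Kloosterman paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the path through the partial sums of a Kloosterman sum modulo a prime, with only one of its two parameters drawn at random, converges in law in $C[0,1]$ to the random Fourier series of Kowalski and Sawin. This settles the tightness problem that they left open. The tightness argument needs only a bound on averaged fourth order correlations of the summands. It also applies to prime powers $p^n$, for every fixed $n\geq2$, and to a large class of trace functions. As an application we determine the tail of the largest partial sum, in a range that is optimal up to an additive constant.
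\end{abstract}

\section{Introduction}
\label{sec:intro}

Joining the successive partial sums of an exponential sum by line segments gives a curve in the complex plane. The study of such curves goes back to~\cite{Lehmer} and~\cite{Loxton}. If the sum depends on a random parameter, the curve is a random element of $C[0,1]$. A functional limit theorem then gives the limit law of every continuous functional at once, for instance that of the largest partial sum.

For Kloosterman sums, the most natural theorem of this kind has been missing. Kowalski and Sawin~\cite{KS} considered the path through the partial sums of
\begin{equation}
\label{eq:Kl}
\Kl_p(a,b)=\frac1{\sqrt p}\sum_{x=1}^{p-1}\exp\Big(2\pi i\,\frac{ax+b\bar x}{p}\Big),
\qquad x\bar x\equiv1 \pmod p,
\end{equation}
where $p$ is prime, $b=1$ and $a$ is uniform on $\F_p^\times$. They showed that its finite dimensional distributions converge to those of a random Fourier series with Sato--Tate coefficients. They obtained tightness, and hence convergence in $C[0,1]$, only after averaging over $b$ as well. The case of fixed $b$ is recorded again as open in~\cite[Chapter~6]{Kowalski}, and to our knowledge it has remained so. The obstacle is that Kolmogorov's criterion asks for a moment bound on each individual interval of summation. The trivial estimate handles intervals much shorter than $\sqrt p$, and completion handles intervals much longer than $\sqrt p$. In between, one needs a power saving for short Kloosterman sums that is not available.

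Later work has met the same obstacle. For moduli $p^n$, with $n\geq2$ fixed and $p\to\infty$, Ricotta and Royer~\cite{RR} proved convergence of the finite dimensional distributions for fixed $b$, and convergence in $C[0,1]$ when both parameters vary. Ricotta, Royer and Shparlinski~\cite{RRS} removed the second average for $n\geq31$, using estimates for short sums that are special to high powers. The opposite regime, with $p$ fixed and $n\to\infty$, is treated in~\cite{MZ}. The largest partial sum is studied in~\cite{Lamzouri}, \cite{Bonolis} and~\cite{ABL}. Autissier, Bonolis and Lamzouri~\cite{ABL} find its doubly exponential tail up to a level that falls short of $(2/\pi)\log\log p$ by a multiple of $\log\log\log p$. They assume a bound for short sums on every interval, and for Kloosterman sums they verify it by averaging over $b$.

Here we remove the second average from these results. We prove convergence in $C[0,1]$ with fixed $b$, for prime moduli and for $p^n$ with any fixed $n\geq2$. We also obtain the tail of the largest partial sum for fixed $b$, up to the level $(2/\pi)\log\log p-O(1)$.

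Our focus on fourth order correlations follows work in survey sampling. Boistard, Lopuha\"a and Ruiz-Gazen~\cite{BLR} prove tightness of processes $\sum_i w_i1_{\{Y_i\leq t\}}$ with dependent weights $w_i$. They compute a fourth moment on a product space, where the marks $Y_i$ are random and independent of the weights. The weights then enter only through their correlations up to order four. Under the conditions (C2$^*$)--(C4$^*$) of that paper, these correlations are summed over all positions, and those of order four are allowed to cancel. A Kloosterman path is a weighted process of the same form, but its marks $x/p$ are deterministic. We make them random by a uniform rotation, which does not affect the modulus of continuity. Fourth order correlations on a short interval are thereby replaced by complete sums, and Weil's bound suffices.

The other ingredients of the tightness proof are classical. Averaging over the position of an interval is used for character sums in~\cite{DE} and for trace functions in~\cite{FKMRRS}. Our fourth moment formula is a finite form of Sussman's identity for radar ambiguity functions~\cite{Sussman}. Passing from integrated increments to a modulus of continuity is the idea of Garsia, Rodemich and Rumsey~\cite{GRR}.

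Section~\ref{sec:notation} introduces the paths and the product space. Section~\ref{sec:tight} contains the conditions and the general tightness results, and Section~\ref{sec:Kl} the limit theorems for Kloosterman paths. Other families are considered in Section~\ref{sec:examples}, and the largest partial sum in Section~\ref{sec:max}. After a short discussion in Section~\ref{sec:discussion}, the proofs are given in Section~\ref{sec:proofs}.

\section{Notations and assumptions}
\label{sec:notation}

Write $e(z)=\exp(2\pi iz)$, $e_q(x)=e(x/q)$ and $\Z_q=\Z/q\Z$, where $q\geq2$. Let $f:\Z_q\to\mathbb C$ be given, and let $a$ be uniform on $\Z_q$. Probability and expectation with respect to $a$ are denoted by $\PP_a$ and $\E_a$, and $\|\cdot\|_r$ is the norm of $L^r(\PP_a)$. The uniform law on the units of $\Z_q$ is denoted by $\PP_a^\times$. If $q$ is a power of a prime $p$, then $\PP_a^\times\leq2\PP_a$, and the two laws are at total variation distance $1/p$.

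Define the weights $\xi_x=f(x)e_q(ax)$ and the path
\begin{equation}
\label{eq:path}
S(t)=\frac1{\sqrt q}\int_0^{qt}\xi_{\lceil y\rceil}\,\mathrm dy,\qquad t\in\mathbb R.
\end{equation}
It is piecewise linear, with $S(k/q)=q^{-1/2}\sum_{x=1}^k\xi_x$. We regard its restriction to $[0,1]$ as a random element of the space $C[0,1]$ of complex continuous functions, with norm $\|\cdot\|_\infty$. For $0<\gamma<1$, let $H^\gamma$ be the closure of the Lipschitz functions on $[0,1]$ in the H\"older norm of order $\gamma$. For $0<\delta\leq1$, put
\[
\Delta_\delta(s)=S(s+\delta)-S(s),
\qquad
\omega(\delta)=\sup_{s,t\in\mathbb R,\ |t-s|\leq\delta}|S(t)-S(s)|.
\]
The function $\Delta_\delta$ has period one.

Next, let $s$ be uniform on $[0,1)$ and independent of $a$, and write $\E_{a,s}$ for expectation on the product space. Then $s=(r+\theta)/q$, where $r$ is uniform on $\{0,\ldots,q-1\}$ and $\theta$ is independent of $r$ and uniform on $[0,1)$. We have
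\begin{equation}
\label{eq:window}
\Delta_\delta(s)=\frac1{\sqrt q}\sum_{x\in\Z_q}g_{\theta,\delta}(x)\,\xi_{x+r},
\end{equation}
where the \emph{window} $g_{\theta,\delta}(x)$ is the Lebesgue measure of the set of $y\in(\theta,\theta+q\delta]$ with $\lceil y\rceil\equiv x\pmod q$. Every window $g=g_{\theta,\delta}$ satisfies
\begin{equation}
\label{eq:gprop}
0\leq g\leq1,\qquad
\sum_{x\in\Z_q}g(x)=q\delta,\qquad
\sum_{x\in\Z_q}|g(x+1)-g(x)|\leq2.
\end{equation}

The correlation $\E_a[\xi_{x_1}\xi_{x_2}\bar\xi_{x_3}\bar\xi_{x_4}]$ vanishes unless $x_1+x_2=x_3+x_4$ in $\Z_q$. The remaining correlations, averaged over position, are
\[
\rho(u,w)=\frac1q\sum_{x\in\Z_q}f(x)f(x+u+w)\overline{f(x+u)}\,\overline{f(x+w)}.
\]
They are described by the ambiguity function
\[
A_f(u,v)=\sum_{x\in\Z_q}f(x+u)\overline{f(x)}\,e_q(vx),\qquad u,v\in\Z_q.
\]
Indeed, Parseval's identity for $x\mapsto f(x+u)\overline{f(x)}$ gives
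\begin{equation}
\label{eq:rho}
\rho(u,w)=\frac1{q^2}\sum_{v\in\Z_q}|A_f(u,v)|^2e_q(-vw).
\end{equation}
Throughout, $C,C_0,C_1,\ldots$ are positive absolute constants, and $X\ll Y$ means $|X|\leq CY$.

\section{Tightness for paths of partial sums}
\label{sec:tight}

We use the following two conditions.
\begin{itemize}
\item[(C1)] $|f(x)|\leq K_1$ for all $x\in\Z_q$.
\item[(C2)] $|A_f(u,v)|\leq K_2\sqrt q$ for all $(u,v)\neq(0,0)$.
\end{itemize}
By~\eqref{eq:rho}, condition (C2) bounds the Fourier coefficients of the averaged fourth order correlations. It involves complete sums only. In contrast with the criteria of~\cite{KS} and~\cite{ABL}, nothing is assumed about short sums.

\begin{theorem}
\label{th:tight}
Suppose that (C1) and (C2) hold. Then, for $0<\delta\leq1$,
\[
\E_a\,\omega(\delta)^4\leq C\,(K_1^4+K_2^2)\,\delta.
\]
For any sequence of moduli and functions along which $K_1$ and $K_2$ are bounded, the laws of the paths are tight in $C[0,1]$, and in $H^\gamma$ for each $\gamma<1/4$.
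\end{theorem}

For prime power moduli, the sums $A_f(u,v)$ can have degenerate critical points, and (C2) is too strong. We then use an averaged version.
\begin{itemize}
\item[(C2$^*$)] For all $\theta\in[0,1)$ and $\delta\in(0,1]$, the window $g=g_{\theta,\delta}$ satisfies
\[
\frac1{q^4}\sum_{u,v\in\Z_q}|A_f(u,v)|^2|A_g(u,v)|^2\leq K_3\delta^2+\varepsilon\delta.
\]
\end{itemize}

\begin{proposition}
\label{prop:tight}
Suppose that (C1) and (C2$^*$) hold. Then, for $0<\delta\leq1$,
\[
\E_a\,\omega(\delta)^4\leq C\big\{(K_1^4+K_3)\,\delta+\varepsilon(\log q)^4\big\}.
\]
\end{proposition}

\section{Functional limit theorems for the Kloosterman paths}
\label{sec:Kl}

Let $q=p^n$, with $p$ an odd prime, and let $b$ be prime to $p$. The \emph{Kloosterman path} $\K_{q,b}$ is the path~\eqref{eq:path} for
\begin{equation}
\label{eq:fKl}
f(x)=e_q(b\bar x)\quad\text{if }p\nmid x,\qquad f(x)=0\quad\text{if }p\mid x.
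\end{equation}
The parametrizations in~\cite{KS} and~\cite{RR} skip the multiples of $p$. This changes the path by $O(q^{-1/2})$ in the supremum norm, and has no effect on limits in $C[0,1]$.

We start with $q=p$. Let $(\ST_h)_{h\in\Z}$ be independent, with the Sato--Tate density $(2\pi)^{-1}\sqrt{4-z^2}$ on $[-2,2]$. The series of Kowalski and Sawin is
\begin{equation}
\label{eq:limit}
\K(t)=t\,\ST_0+\sum_{h\neq0}\frac{e(ht)-1}{2\pi ih}\,\ST_h,\qquad t\in[0,1],
\end{equation}
summed symmetrically. The sums $\Kl_p(a,b)$ are real, and Weil's bound gives $|\Kl_p(a,b)|\leq2$. To identify the limit we use the following known estimate.
\begin{itemize}
\item[(D)] There is an absolute constant $C_0\geq1$ such that, for all $b\in\F_p^\times$, $k\geq1$ and integers $h_1,\ldots,h_k$ with $|h_i|<p/2$,
\[
\Big|\E_a\prod_{i=1}^k\Kl_p(a-h_i,b)-\E\prod_{i=1}^k\ST_{h_i}\Big|\leq\frac{C_0^k}{\sqrt p}.
\]
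\end{itemize}
This rests on Deligne's Riemann Hypothesis and on Katz's computation of monodromy groups~\cite{Katz}. See~\cite{FKM} and~\cite{KS} for fixed $k$, and~\cite{PG} and~\cite{ABL} for the dependence on $k$. That dependence arises because the tensor product of the $k$ translated Kloosterman sheaves has rank $2^k$ and first Betti number at most $(k+1)2^k$. It is needed only in Section~\ref{sec:max}.

\begin{theorem}
\label{th:prime}
For each odd prime $p$, let $b_p\in\F_p^\times$ be arbitrary, and let $a$ be uniform on $\F_p^\times$. As $p\to\infty$, the path $\K_{p,b_p}$ converges in law to $\K$ in $C[0,1]$, and in $H^\gamma$ for each $\gamma<1/4$.
\end{theorem}

The case $b_p=1$ is the problem left open in~\cite{KS}. Since $b_p$ is arbitrary, the two-parameter theorem of that paper follows by averaging. We also obtain cancellation in short sums, on all intervals simultaneously, for most $a$.

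\begin{corollary}
\label{cor:short}
For $b\in\F_p^\times$ and $1\leq H\leq p$,
\[
\frac1p\sum_{a\in\F_p}\ \max_{|I|\leq H}\Big|\sum_{x\in I,\ p\nmid x}e_p(ax+b\bar x)\Big|^4\ll pH,
\]
where the maximum is over all intervals $I$ of at most $H$ integers.
\end{corollary}

At the critical length $H=\sqrt p$, the typical size of the maximum is thus $O(p^{3/8})$, against the trivial bound $p^{1/2}$.

We turn to prime powers. Let $\K^*$ be the series~\eqref{eq:limit} in which the $\ST_h$ are replaced by independent variables with law
\[
\tfrac12\delta_0+\frac{1_{(-2,2)}(z)}{2\pi\sqrt{4-z^2}}\,\mathrm dz.
\]
Ricotta and Royer~\cite[Theorem~A]{RR} proved that, for fixed $n\geq2$ and a fixed integer $b\neq0$, the finite dimensional distributions of $\K_{p^n,b}$ under $\PP_a^\times$ converge to those of $\K^*$ as $p\to\infty$.

\begin{theorem}
\label{th:power}
Let $q=p^n$, with $p$ an odd prime and $n\geq2$, and let $p\nmid b$.
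\begin{itemize}
\item[(i)] The function~\eqref{eq:fKl} satisfies (C2$^*$) with $K_3=48$ and $\varepsilon=192/p$.
\item[(ii)] Fix $n\geq2$ and an integer $b\neq0$, and let $a$ be uniform on the units of $\Z_q$. As $p\to\infty$, the path $\K_{p^n,b}$ converges in law to $\K^*$ in $C[0,1]$.
\end{itemize}
\end{theorem}

Part (ii) supplies the cases $2\leq n\leq30$, which are not covered by~\cite{RRS}.

\section{Examples}
\label{sec:examples}

\subsection{Trace functions}

Condition (C2) is not special to Kloosterman sums. We use the terminology of~\cite{FKMS}. In particular, the conductor of a sheaf is the sum of its rank, its number of singularities and its Swan conductors.

\begin{proposition}
\label{prop:trace}
Let $p$ be a prime with $p>c$. Suppose that one of the following holds.
\begin{itemize}
\item[(i)] $f$ is the trace function of a geometrically irreducible middle extension sheaf on the affine line over $\F_p$, pure of weight zero, with conductor at most $c$ and at least one singularity in the affine line.
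\item[(ii)] $f(x)=e_p(P(x))$, where $P\in\F_p[x]$ and $3\leq\deg P\leq c$.
\end{itemize}
Then (C1) and (C2) hold with constants depending only on $c$. Hence, for fixed $c$, the corresponding paths form a tight family.
\end{proposition}

Part (i) includes $e_p(R(x))$ for a rational function $R$ of bounded degree with a finite pole, nontrivial multiplicative characters, and hyper-Kloosterman sums of bounded rank. For each of these, convergence of the finite dimensional distributions is therefore equivalent to convergence in $C[0,1]$.

\subsection{Quadratic phases}

Some condition beyond bounded summands and bounded complete sums is necessary. Take $f(x)=e_p(x^2)$. Then $|f|=1$ and $|S(1)|=1$ for every $a$, but $|A_f(u,-2u)|=p$. If $2x_0+a\equiv0\pmod p$, then $\xi_{x_0+k}=\xi_{x_0}e_p(k^2)$. For $1\leq k\leq\sqrt p/3$, the real part of $e_p(k^2)$ is at least $3/4$. Hence $\omega(p^{-1/2})\geq1/5$ for every $a$ and all large $p$, and these paths are not tight.

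\section{The maximum functional}
\label{sec:max}

The supremum norm of the Kloosterman path is the largest normalized partial sum,
\[
N_{p,b}(a)=\|\K_{p,b}\|_\infty=\frac1{\sqrt p}\max_{1\leq k<p}\Big|\sum_{x=1}^ke_p(ax+b\bar x)\Big|.
\]
By Theorem~\ref{th:prime} it converges in law to $\|\K\|_\infty$. Since Theorem~\ref{th:tight} is quantitative, we can also let the level grow with $p$.

\begin{theorem}
\label{th:max}
There are absolute constants $B,C>0$ such that, for every prime $p$, every $b\in\F_p^\times$ and every $V$ with $B\leq V\leq(2/\pi)\log\log p-B$,
\[
\exp\big(-Ce^{\pi V/2}\big)\leq\PP_a^\times(N_{p,b}>V)\leq\exp\big(-C^{-1}e^{\pi V/2}\big).
\]
\end{theorem}

The upper end of the range is optimal up to the value of $B$. Indeed, if $V$ exceeds $(2/\pi)\log\log p$ by a large constant, then both bounds lie strictly between $0$ and $1/(p-1)$, and the probability cannot. Averaging over $b$ extends the estimate of~\cite{ABL} for the two-parameter family to this range.

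\section{Discussion}
\label{sec:discussion}

We have not proved the short sum estimate on each individual interval that is sought in~\cite{KS}. Our results show that tightness does not require it, because the position of the interval can be averaged out at no cost.

The restriction $\gamma<1/4$ comes from the use of fourth moments. Reaching every $\gamma<1/2$ would mean almost square root cancellation on all intervals for most $a$, which our argument does not give. We have also used that the random parameter enters through the factor $e_q(ax)$. For other one-parameter families the rotation is still available, but the fourth order correlations no longer reduce to~\eqref{eq:rho}, and their estimation requires further work.

\section{Proofs}
\label{sec:proofs}

We first compute the fourth moment of an increment on the product space. We then show that such averaged moments control the modulus of continuity.

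\begin{lemma}
\label{lem:moment}
For every $g:\Z_q\to\mathbb R$,
\begin{equation}
\label{eq:identity}
\frac1q\sum_{r\in\Z_q}\E_a\Big|\sum_xg(x)\xi_{x+r}\Big|^4
=\frac1{q^2}\sum_{u,v}|A_f(u,v)|^2|A_g(u,v)|^2,
\end{equation}
and
\begin{equation}
\label{eq:moyal}
\sum_{u,v}|A_g(u,v)|^2=q\Big(\sum_xg(x)^2\Big)^2.
\end{equation}
\end{lemma}

\begin{proof}
Expand the fourth power. The expectation over $a$ keeps only the quadruples with $x_1+x_2=x_3+x_4$. Each of these can be written in exactly one way as $(x,x+u+w,x+u,x+w)$. After averaging over $r$, the left hand side of~\eqref{eq:identity} equals
\[
\sum_{u,w}\rho(u,w)\sum_xG_u(x)G_u(x+w),\qquad G_u(x)=g(x)g(x+u).
\]
Insert~\eqref{eq:rho}. Since $G_u$ is real,
\[
\sum_{w,x}G_u(x)G_u(x+w)e_q(-vw)=|A_g(u,v)|^2,
\]
which proves~\eqref{eq:identity}. By Parseval's identity, $\sum_v|A_g(u,v)|^2=q\sum_xG_u(x)^2$. Summing over $u$ gives~\eqref{eq:moyal}.
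\end{proof}

\begin{lemma}
\label{lem:chain}
For $j\geq0$, let
\[
R_j=\Big(2^j\int_0^1|\Delta_{2^{-j}}(s)|^4\,\mathrm ds\Big)^{1/4}.
\]
Then $\omega(2^{-j})\leq\sum_{i\geq j}R_i$.
\end{lemma}

\begin{proof}
By H\"older's inequality and periodicity, every interval $I$ of length at most $2^{-j}$ satisfies
\begin{equation}
\label{eq:holder}
2^j\int_I|\Delta_{2^{-j}}(s)|\,\mathrm ds\leq R_j.
\end{equation}
Put $m_j(t)=2^j\int_t^{t+2^{-j}}S(y)\,\mathrm dy$. Then $m_j'=2^j\Delta_{2^{-j}}$, so~\eqref{eq:holder} gives $|m_j(t)-m_j(t')|\leq R_j$ for $|t-t'|\leq2^{-j}$. Moreover,
\[
m_i(t)-m_{i+1}(t)=2^i\int_t^{t+2^{-i-1}}\Delta_{2^{-i-1}}(s)\,\mathrm ds,
\]
which has modulus at most $R_{i+1}/2$, again by~\eqref{eq:holder}. Since $m_i(t)\to S(t)$, it follows that $|S(t)-m_j(t)|\leq\frac12\sum_{i>j}R_i$ for all $t$. The triangle inequality finishes the proof.
\end{proof}

\paragraph{Proof of Theorem~\ref{th:tight}}
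By~\eqref{eq:window} and~\eqref{eq:identity},
\begin{equation}
\label{eq:increment}
\E_{a,s}|\Delta_\delta(s)|^4
=\int_0^1\frac1{q^4}\sum_{u,v}|A_f(u,v)|^2|A_{g_{\theta,\delta}}(u,v)|^2\,\mathrm d\theta.
\end{equation}
For a window $g$ we have $A_g(0,0)=\sum_xg(x)^2\leq q\delta$, by~\eqref{eq:gprop}. With (C1), the term $(u,v)=(0,0)$ contributes at most $K_1^4\delta^2$ to~\eqref{eq:increment}. With (C2) and~\eqref{eq:moyal}, the other terms contribute at most
\[
q^{-4}\cdot K_2^2q\cdot q(q\delta)^2=K_2^2\delta^2.
\]
Hence $\E_aR_i^4\leq K2^{-i}$, where $K=K_1^4+K_2^2$. Choose $j$ with $2^{-j-1}<\delta\leq2^{-j}$. By Lemma~\ref{lem:chain} and Minkowski's inequality,
\[
\|\omega(\delta)\|_4\leq K^{1/4}\sum_{i\geq j}2^{-i/4}\ll(K\delta)^{1/4}.
\]
This is the stated inequality.

Now let $\gamma<\gamma'<1/4$. The H\"older seminorm of $S$ of order $\gamma'$ is at most $2\sum_{j\geq0}2^{j\gamma'}\omega(2^{-j})$, and this is bounded in $L^4(\PP_a)$ in terms of $K$ and $\gamma'$. Functions that vanish at $0$ and have $\gamma'$-seminorm below a given constant form a compact set in $H^\gamma$ and in $C[0,1]$. Tightness follows from Markov's inequality.
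\tqed

\paragraph{Proof of Proposition~\ref{prop:tight}}
By~\eqref{eq:increment} and (C2$^*$), we have $\E_aR_i^4\leq K_32^{-i}+\varepsilon$. We use this for the $O(\log q)$ indices with $2^i<q$. If $2^i\geq q$, then the bound $|\Delta_\delta|\leq K_1\sqrt q\,\delta$ gives
\[
R_i^4\leq K_1^4q^22^{-3i}\leq K_1^42^{-i}.
\]
Now apply Lemma~\ref{lem:chain} and Minkowski's inequality as before.
\tqed

\bigskip

To identify the limit, we approximate the path by a truncated Fourier series. For $h\in\Z$, let
\[
y_h=\frac1{\sqrt q}\sum_{x\in\Z_q}f(x)e_q((a-h)x),
\qquad
c_h=\int_0^1e(hz/q)\,\mathrm dz.
\]
Then $|c_h|\leq1$ and $|c_h-1|\leq\pi|h|/q$. For an integer $L\geq1$, define
\begin{equation}
\label{eq:trunc}
S^{(L)}(t)=ty_0+\sum_{0<|h|\leq L}\frac{e(ht)-1}{2\pi ih}\,c_hy_h.
\end{equation}

\begin{lemma}
\label{lem:trunc}
We have $\|S-S^{(L)}\|_\infty\ll\log(2L)\,\omega(1/L)$.
\end{lemma}

\begin{proof}
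Since $y_0=S(1)$, the function $P(t)=S(t)-ty_0$ is continuous with period one, and $P(0)=0$. On $((x-1)/q,x/q)$ we have $S'=\sqrt q\,\xi_x$. Hence $\int_0^1S'(t)e(-ht)\,\mathrm dt=c_hy_h$, and for $h\neq0$ the $h$-th Fourier coefficient of $P$ is $c_hy_h/(2\pi ih)$. If $P_L$ is the $L$-th partial sum of the Fourier series of $P$, then
\[
S(t)-S^{(L)}(t)=(P-P_L)(t)-(P-P_L)(0).
\]
Because $|y_0|\leq L\omega(1/L)$, the modulus of continuity of $P$ at $1/L$ is at most $2\omega(1/L)$. By the theorems of Lebesgue and Jackson (see~\cite[Chapters~II--III]{Zygmund}), $\|P-P_L\|_\infty$ is at most $C\log(2L)$ times this modulus.
\end{proof}

\paragraph{Proof of Theorem~\ref{th:prime} and Corollary~\ref{cor:short}}
Condition (C1) holds with $K_1=1$. We claim that (C2) holds with $K_2=4$. If $u=0$ and $v\neq0$, then $A_f(0,v)=-1$. If $u\neq0$, then
\[
A_f(u,v)=\sum_{x\neq0,-u}e_p\Big(\frac b{x+u}-\frac bx+vx\Big).
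\]
We use Weil's bound in the following form (see~\cite{MM}). If a rational function $R$ has $m\geq1$ poles on the projective line, all of them simple, then the sum of $e_p(R(x))$ over the remaining points of $\mathbf P^1(\F_p)$ has modulus at most $(2m-2)\sqrt p$. For $v\neq0$ we have $m=3$, which gives $4\sqrt p$. For $v=0$ we have $m=2$ and the point at infinity is omitted, which gives $2\sqrt p+1$. This proves the claim.

By Theorem~\ref{th:tight}, $\E_a\omega(\delta)^4\ll\delta$, uniformly in $p$ and $b$. Taking $\delta=H/p$ and multiplying by $p^2$ gives the corollary. Together with Lemma~\ref{lem:trunc}, we also obtain
\begin{equation}
\label{eq:remainder}
\E_a\|S-S^{(L)}\|_\infty^4\ll\frac{(\log2L)^4}{L},
\end{equation}
uniformly in $p$ and $b$.

Here $y_h=\Kl_p(a-h,b)$. Let $\K^{(L)}$ be the series~\eqref{eq:limit} restricted to $|h|\leq L$. For fixed $L$, estimate (D) and the method of moments show that $(y_h)_{|h|\leq L}$ converges in law to $(\ST_h)_{|h|\leq L}$. Since $c_h\to1$, it follows that $S^{(L)}$ converges in law to $\K^{(L)}$. In the same way, $S^{(L')}-S^{(L)}$ converges in law to $\K^{(L')}-\K^{(L)}$ for $L'>L$. By~\eqref{eq:remainder} and Fatou's lemma, the sequence $\K^{(L)}$ is therefore Cauchy in $L^4$ for the supremum norm, and its limit is $\K$.

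Now~\eqref{eq:remainder} and~\cite[Theorem~3.2]{Billingsley} show that $S$ converges in law to $\K$ in $C[0,1]$. The laws are tight in $H^\gamma$ by Theorem~\ref{th:tight}, so the convergence holds there as well. Finally, $\PP_a$ may be replaced by $\PP_a^\times$, since their total variation distance is $1/p$.
\tqed

\bigskip

For prime powers we need the standard stationary phase evaluation, see~\cite[Section~12.3]{IK}.

\begin{lemma}
\label{lem:phase}
Let $q=p^n$, with $p$ odd and $n\geq2$. Let $\varphi$ be a quotient of integer polynomials whose denominator does not vanish at $r$ modulo $p$. Let $\Sigma$ be the sum of $e_q(\varphi(x))$ over $x\in\Z_q$ with $x\equiv r\pmod p$. If $p\nmid\varphi'(r)$, then $\Sigma=0$. If $p\mid\varphi'(r)$ and $p\nmid\varphi''(r)$, then $|\Sigma|=\sqrt q$.
\end{lemma}

\begin{proof}
Let $m=\lfloor n/2\rfloor$ and write $x=y+p^{n-m}z$. Summing over $z$ modulo $p^m$ gives a factor $p^m$ if $p^m\mid\varphi'(y)$, and zero otherwise. In the first case of the lemma, no $y$ remains. In the second case, Hensel's lemma leaves one class of $y$ modulo $p^m$. The sum over this class is a single term for even $n$, and a quadratic Gauss sum of modulus $\sqrt p$ for odd $n$.
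\end{proof}

\paragraph{Proof of Theorem~\ref{th:power}}
For $r\in\F_p^\times$, let $f_r$ be equal to $f$ on the class $r$ modulo $p$, and zero elsewhere. Write $\widehat{f_r}(z)=\sum_xf_r(x)e_q(zx)$, and define $\widehat f$ likewise. Lemma~\ref{lem:phase}, applied to $\varphi(x)=zx+b/x$, shows that $|\widehat{f_r}(z)|=\sqrt q$ if $zr^2\equiv b\pmod p$, and $\widehat{f_r}(z)=0$ otherwise. In particular, $|\widehat f|\leq2\sqrt q$.

Decompose $A_f=\sum_{r,r'}A_{r,r'}$, where
\[
A_{r,r'}(u,v)=\sum_xf_{r'}(x+u)\overline{f_r(x)}\,e_q(vx).
\]
We have $\sum_uA_{r,r'}(u,v)e_q(zu)=\widehat{f_{r'}}(z)\overline{\widehat{f_r}(z-v)}$, and the same formula holds for $A_f$ with $\widehat f$. By Parseval's identity, for every $v$,
\begin{equation}
\label{eq:marginal}
\sum_u|A_{r,r'}(u,v)|^2\leq\frac{q^2}p,
\qquad
\sum_u|A_f(u,v)|^2\leq16q^2.
\end{equation}

Suppose first that $p\nmid v$. The sum $A_{r,r'}(u,v)$ vanishes unless $r'\equiv r+u\pmod p$. In that case it is of the form in Lemma~\ref{lem:phase}, with $\varphi(x)=b/(x+u)-b/x+vx$. It is then zero unless
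\begin{equation}
\label{eq:critical}
v\equiv b\,(r'^{-2}-r^{-2})\pmod p.
\end{equation}
For given $u$ and $v$, this is a polynomial equation of degree four in $r$, so it has at most four solutions. A solution contributes a term of modulus $\sqrt q$, unless also $p\mid\varphi''(r)$, that is, $r'^3\equiv r^3$.

Let $\Omega_v$ be the set of pairs $(r,r')$ that satisfy both~\eqref{eq:critical} and $r'^3\equiv r^3$. For such a pair, $r'=\zeta r$ with $\zeta^3=1$, and $\zeta\neq1$ because $p\nmid v$. Moreover, $vr^2=b(\zeta^{-2}-1)$ in $\F_p$. Hence $\Omega_v$ has at most four elements. With $D(u,v)=\sum_{(r,r')\in\Omega_v}|A_{r,r'}(u,v)|$, we conclude from~\eqref{eq:marginal} that
\begin{equation}
\label{eq:split}
|A_f(u,v)|^2\leq32q+2D(u,v)^2,
\qquad
\sum_uD(u,v)^2\leq\frac{16q^2}p,
\qquad p\nmid v.
\end{equation}

Now let $g=g_{\theta,\delta}$ and $H=q\delta$, and represent $v$ by an integer with $|v|<q/2$. By~\eqref{eq:gprop}, the function $x\mapsto g(x+u)g(x)$ has sum at most $H$ and total variation at most $4$. Hence $|A_g(u,v)|\leq H$, and summation by parts gives
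\[
|A_g(u,v)|\leq\frac4{|1-e_q(v)|}\leq\frac q{|v|},\qquad v\neq0.
\]
For $m=1$ or $m=p$, it follows that
\begin{equation}
\label{eq:decay}
\sum_{v\neq0,\ m\mid v}\max_u|A_g(u,v)|^2
\leq2\int_0^\infty\min\Big(H,\frac q{mz}\Big)^2\mathrm dz=\frac{4Hq}m.
\end{equation}
We split $\sum_{u,v}|A_f|^2|A_g|^2$ into three parts. By~\eqref{eq:marginal}, the terms with $v=0$ contribute at most $16q^2H^2$. By~\eqref{eq:marginal} and~\eqref{eq:decay}, those with $v\neq0$ and $p\mid v$ contribute at most $64q^3H/p$. By~\eqref{eq:split}, \eqref{eq:moyal} and~\eqref{eq:decay}, those with $p\nmid v$ contribute at most $32q^2H^2+128q^3H/p$. Adding these and dividing by $q^4$ proves part (i).

For part (ii), note that $(\log q)^4/p\to0$ when $n$ is fixed. Proposition~\ref{prop:tight} and $\PP_a^\times\leq2\PP_a$ give
\[
\limsup_{p\to\infty}\PP_a^\times(\omega(\delta)>\eta)\ll\frac{\delta}{\eta^4},\qquad\eta>0.
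\]
Since $S(0)=0$, the paths are tight by~\cite[Theorem~7.3]{Billingsley}. The convergence of the finite dimensional distributions, quoted from~\cite{RR} in Section~\ref{sec:Kl}, completes the proof.
\tqed

\paragraph{Proof of Proposition~\ref{prop:trace}}
In case (i), let $\mathcal F$ be the sheaf and $d\leq c$ its rank. Then (C1) holds with $K_1=c$. The function $x\mapsto f(x+u)e_p(vx)$ is the trace function of
\[
\mathcal G=[+u]^*\mathcal F\otimes\mathcal L_{e_p(vx)}.
\]
This sheaf is geometrically irreducible and pure of weight zero, and its conductor is bounded in terms of $c$. By the quasi-orthogonality form of Deligne's theorem (see~\cite{FKMS}), $|A_f(u,v)|$ is at most a constant depending on $c$ times $\sqrt p$, unless $\mathcal G$ and $\mathcal F$ are geometrically isomorphic.

Suppose that they are. The singularities of $\mathcal F$ in the affine line then form a nonempty set, with fewer than $p$ elements, that is invariant under translation by $u$. This forces $u=0$. Comparing determinants shows that $\mathcal L_{e_p(dvx)}$ is geometrically trivial, and hence $v=0$, because $d<p$. This proves (C2).

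In case (ii), we have $A_f(0,v)=0$ for $v\neq0$. For $u\neq0$, the polynomial $P(x+u)-P(x)+vx$ has degree $\deg P-1$, which lies between $2$ and $p-1$. Weil's bound gives $|A_f(u,v)|\leq c\sqrt p$. In both cases, tightness follows from Theorem~\ref{th:tight}.
\tqed

\bigskip

As in~\cite{ABL}, we bound the maximum by treating the low frequencies deterministically and the others by moments. A sharper form of the next lemma is proved in that paper. We include a short argument for the form that we need.

\begin{lemma}
\label{lem:head}
For $M\geq1$, real $t$ and real numbers $z_h\in[-2,2]$,
\[
\Big|\sum_{0<|h|\leq M}\frac{e(ht)-1}{2\pi ih}\,z_h\Big|\leq\frac2\pi(\log M+2).
\]
\end{lemma}

\begin{proof}
Multiply the sum by $e^{i\phi}$, with $\phi$ chosen so that the result is real and nonnegative. It then equals
\[
\sum_{0<|h|\leq M}\frac{\sin(2\pi ht+\phi)-\sin\phi}{2\pi h}\,z_h.
\]
For every real $x$,
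\begin{align*}
\sum_\pm|\sin(\pm x+\phi)-\sin\phi|
&=2\max\big\{|\cos\phi\sin x|,\ |\sin\phi|(1-\cos x)\big\}\\
&\leq2(1-|\sin\phi|\cos x),
\end{align*}
where the first entry of the maximum is bounded by the Cauchy--Schwarz inequality. Our sum is therefore at most
\[
\frac2\pi\sum_{h=1}^M\frac{1-|\sin\phi|\cos(2\pi ht)}h.
\]
It remains to apply Young's inequality $\sum_{h=1}^Mh^{-1}\cos(hx)\geq-1$, see~\cite{Young}.
\end{proof}

\paragraph{Proof of Theorem~\ref{th:max}}
Write $N=N_{p,b}$. Let $M$ be an integer with $2\leq M\leq c\log p$, where $c\leq1/32$ is a small absolute constant. Note that $p$ is large when $c$ is small. Put $L_j=M2^j$, and choose $J$ such that $L=L_J$ satisfies $p^{1/8}\leq L<2p^{1/8}$. By~\eqref{eq:remainder},
\begin{equation}
\label{eq:high}
\PP_a\big(\|S-S^{(L)}\|_\infty>1\big)\ll p^{-1/8}(\log p)^4.
\end{equation}
Let $Q$ be a polynomial of degree at most $k$ in variables indexed by $|h|\leq L$, and let $[Q]$ be the sum of the moduli of its coefficients. Then (D) gives
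\begin{equation}
\label{eq:poly}
|\E_aQ(y)-\E Q(\ST)|\leq C_0^k\,[Q]\,p^{-1/2}.
\end{equation}

\emph{Upper bound.}
By Lemma~\ref{lem:head}, together with $|y_h|\leq2$ and $|c_h-1|\leq\pi|h|/p$,
\begin{equation}
\label{eq:low}
\|S^{(M)}\|_\infty\leq\frac2\pi\log M+5.
\end{equation}
Furthermore, $S^{(L)}(t)-S^{(M)}(t)=\sum_{j=1}^J(T_j(t)-T_j(0))$, where
\[
T_j(t)=\sum_{L_j/2<|h|\leq L_j}\frac{e(ht)}{2\pi ih}\,c_hy_h.
\]
This is a linear form in $L_j$ of the variables $y_h$, with coefficients of modulus at most $1/(\pi L_j)$. Khintchine's inequality, applied conditionally on the $|\ST_h|$, bounds the $2k$-th absolute moment of the same form in the $\ST_h$ by
\[
k^k\Big(\frac4{\pi^2L_j}\Big)^k\leq\Big(\frac k{L_j}\Big)^k.
\]
Hence, by~\eqref{eq:poly},
\[
\E_a|T_j(t)|^{2k}\leq(k/L_j)^k+C_0^{2k}p^{-1/2}.
\]
By Bernstein's inequality for trigonometric polynomials, $\|T_j\|_\infty$ is at most twice the maximum of $|T_j|$ over $8L_j$ equally spaced points.

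Fix $A\geq C_0$ such that $5j^4A^{-2}2^{-j}\leq e^{-j/2}$ for all $j\geq1$, and take $k=\lceil4M/j\rceil+2$. Then $k\leq5M$ and $jk/2\geq2M+j$. Also $j^{4k}\leq j^{12}e^{6M}$, because $(\log j)/j\leq1/e$. Markov's inequality gives
\begin{align*}
\PP_a\Big(\|T_j\|_\infty>\frac{2A}{j^2}\Big)
&\leq8L_j\Big\{\Big(\frac{j^4k}{A^2L_j}\Big)^k+\frac{j^{4k}}{\sqrt p}\Big\}\\
&\leq8M2^j\Big\{e^{-2M-j}+\frac{j^{12}e^{6M}}{\sqrt p}\Big\}.
\end{align*}
Since $e^M\leq p^{1/32}$, the sum of these bounds over $j\leq J$ is
\[
\ll Me^{-2M}+p^{-3/16}(\log p)^{12}\ll e^{-M}.
\]
Combining this with~\eqref{eq:high} and~\eqref{eq:low}, we obtain
\begin{equation}
\label{eq:upper}
\PP_a^\times\Big(N>\frac2\pi\log M+C_1\Big)\leq C_2e^{-M}.
\end{equation}

\emph{Lower bound.}
We use a nonnegative polynomial weight, in the spirit of the resonance method~\cite{Sound}. By~\eqref{eq:trunc}, the imaginary part of $S^{(L)}(1/2)$ is $Z(y)$, where
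\[
Z(z)=\frac1\pi\sum_{h\text{ odd},\ |h|\leq L}\frac{\operatorname{Re}c_h}h\,z_h.
\]
Let $\mathcal O$ be the set of odd $h$ with $|h|\leq M$. Put $d_h=\lceil(M/|h|)^{1/2}\rceil$ and
\[
W(z)=\prod_{h\in\mathcal O}\Big(1+\frac{\operatorname{sgn}(h)z_h}2\Big)^{d_h}.
\]
The degree of $W$ is at most $8M$. Thus $0\leq W(y)\leq2^{8M}$ and $[W]\leq(3/2)^{8M}$. Also $\E W(\ST)\geq1$, by independence and Jensen's inequality.

Under the Sato--Tate law tilted by $(1+z/2)^d$, the variable $(2+z)/4$ has the beta distribution with parameters $d+3/2$ and $3/2$. The tilted mean of $z$ is therefore $2-6/(d+3)$. The variables with $h\notin\mathcal O$ are not tilted and have mean zero. Since
\[
\sum_{h\in\mathcal O}\frac1{|h|}\geq\log M,
\qquad
\sum_{h\in\mathcal O}\frac1{d_h|h|}\leq4,
\]
we find that
\[
\frac{\E[W(\ST)Z(\ST)]}{\E W(\ST)}
=\frac1\pi\sum_{h\in\mathcal O}\frac{\operatorname{Re}c_h}{|h|}\Big(2-\frac6{d_h+3}\Big)
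\geq\frac2\pi\log M-9.
\]
Put $V_0=(2/\pi)\log M-10$. Then $\E[W(\ST)(Z(\ST)-V_0)]\geq1$. The polynomial $W(Z-V_0)$ has degree at most $8M+1$, and $[W(Z-V_0)]\ll(3/2)^{8M}\log p$. If $c$ is small enough, \eqref{eq:poly} gives
\[
\E_a[W(y)(Z(y)-V_0)]\geq\tfrac12.
\]
It also gives $\E_aZ(y)^2\ll1$. By the Cauchy--Schwarz inequality,
\[
\tfrac12\leq2^{8M}\,\|Z(y)-V_0\|_2\ \PP_a(Z(y)>V_0)^{1/2},
\]
so that $\PP_a(Z(y)>V_0)\geq e^{-C_3M}$, where $C_3$ does not depend on $c$. Decrease $c$ so that $cC_3\leq1/16$, and so that the probability in~\eqref{eq:high} and $1/p$ are both at most $p^{-1/16}/4$. As $N\geq Z(y)-\|S-S^{(L)}\|_\infty$, we conclude that
\begin{equation}
\label{eq:lower}
\PP_a^\times\Big(N>\frac2\pi\log M-11\Big)\geq\tfrac12e^{-C_3M}.
\end{equation}

Finally, given $V$, apply~\eqref{eq:upper} with $M=\lfloor e^{\pi(V-C_1)/2}\rfloor$ and~\eqref{eq:lower} with $M=\lceil e^{\pi(V+11)/2}\rceil$. If $B$ is large enough, both choices satisfy $2\leq M\leq c\log p$ throughout the stated range of $V$, and the first also satisfies $C_2\leq e^{M/2}$. This proves the theorem.
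\tqed

\end{document}
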